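\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Lie}{\mathcal{L}}

\title{Einstein Metrics with Cone Singularities along Minimal Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that a non-degenerate Einstein metric, closed or Poincar\'e-Einstein, can be deformed to Einstein metrics with a cone singularity along any non-degenerate minimal submanifold of codimension two. The cone angle can be any number close to $2\pi$. In the Poincar\'e-Einstein case the submanifold may reach the conformal infinity, which is left unchanged. The existence of these metrics is assumed in the argument of Lewkowycz and Maldacena for the Ryu-Takayanagi formula. We solve the linearized equation in the Bianchi gauge and then pass to a geodesic normal form along the submanifold, where the Jacobi operator controls the trace of the Neumann data. No symmetry or K\"ahler structure is needed.
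\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be an Einstein manifold of dimension $n+1$ with $Ric(g)=\lambda g$, and let $\Sigma\subset M$ be a properly embedded submanifold of codimension two. We work in one of two settings.
\begin{itemize}
\item[(C)] $n\geq 2$ and $M$ is closed.
\item[(PE)] $n\geq 3$, $\lambda=-n$, and $g$ is \textit{Poincar\'e-Einstein}. That is, $M$ is the interior of a compact manifold $\overline{M}$, and $g=x^{-2}(dx^2+g(x))$ in a collar of $\partial\overline{M}$, with $g(x)$ of class $C^2$ up to $x=0$ and $g_0=g(0)$ smooth. The closure of $\Sigma$ is a $C^2$ submanifold of $\overline{M}$, transverse to $\partial\overline{M}$, with smooth and possibly empty boundary $\partial\Sigma$.
\end{itemize}

Let $r$ be the distance to $\Sigma$ and $\theta$ the angle in its normal planes, and fix $0<\alpha<1$. A metric on $M\setminus\Sigma$ is an \textit{edge-cone metric of angle $2\pi\beta$} if near $\Sigma$ it has the form
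\begin{equation}\label{normal}
dr^2+\beta^2r^2(d\theta+a)^2+\gamma+r^{1/\beta}(K_1\cos\theta+K_2\sin\theta)+O(r^{1+\alpha}).
\end{equation}
Here $\gamma$ is a $C^{1,\alpha}$ metric on $\Sigma$, $d\theta+a$ is a $C^{0,\alpha}$ connection form on the normal bundle, and $K_1,K_2$ are continuous symmetric 2-tensors on $\Sigma$. Away from $\Sigma$ our metrics are locally $W^{2,p}$ with $p>n+1$. If they are Einstein, they are therefore analytic in harmonic coordinates [DK].

The exponents $0$ and $1/\beta$ are the first two non-negative indicial roots of the Laplacian on a cone. So we regard $\gamma$ as \textit{Dirichlet data} and $K=(K_1,K_2)$ as \textit{Neumann data} on $\Sigma$. For $\beta=1$, $-\frac12K$ is the second fundamental form. For $\beta\neq1$, a formal computation ([UHIM], [LM]) shows that the Einstein equation forces
\begin{equation}\label{tracefree}
\tr_\gamma K_1=\tr_\gamma K_2=0.
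\end{equation}
Thus one expects $g$ to be a limit of Einstein edge-cone metrics only if $\Sigma$ is minimal.

This paper concerns the converse: if $\Sigma$ is minimal, can a cone be opened along it so that the metric stays Einstein? Lewkowycz and Maldacena [LM] derive the Ryu-Takayanagi formula [RT] by differentiating the action of such a family at $\beta=1$, and Dong's formula for the R\'enyi entropy [Dg] uses the family itself. Both presuppose that it exists. To our knowledge this has been proved only under special geometric assumptions, which we recall below.

We call $g$ \textit{non-degenerate} if the operator $L_g=\nabla^*\nabla-2\mathring{R}$ on symmetric 2-tensors has no $L^2$ kernel. We call a minimal $\Sigma$ \textit{non-degenerate} if its Jacobi operator $J_\Sigma$ has no $L^2$ kernel. We prove the following.

\begin{theorem}\label{main}
Let $(M,g,\Sigma)$ be as in {\rm(C)} or {\rm(PE)}, with $\Sigma$ minimal, and suppose that $g$ and $\Sigma$ are non-degenerate. Then for $\beta$ in an open interval containing $1$ there are edge-cone metrics $g_\beta$ of angle $2\pi\beta$ along $\Sigma$, satisfying \eqref{tracefree}, such that
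$$Ric(g_\beta)=\lambda g_\beta\quad\text{on } M\setminus\Sigma,\qquad g_1=g.$$
The map $\beta\mapsto g_\beta$ is real-analytic with values in the bounded tensors. In case {\rm(PE)}, at points $(x,y)$ of the collar,
\begin{equation}\label{decay}
|g_\beta-g|_g\leq C|\beta-1|\Big(\frac{x}{x+\operatorname{dist}_{g_0}(y,\partial\Sigma)}\Big)^{3/2},
\end{equation}
where the distance is read as $1$ if $\partial\Sigma=\emptyset$. So $g_\beta$ has the same conformal infinity as $g$ on $\partial\overline{M}\setminus\partial\Sigma$.
\end{theorem}

The theorem applies, for instance, to every closed totally geodesic submanifold of codimension two in a closed hyperbolic manifold. It also applies to the Ryu-Takayanagi surface in $\mathbb{H}^{n+1}$ of every smooth strictly star-shaped domain in $\mathbb{R}^{n-1}$. The result is perturbative in the angle. We claim neither uniqueness nor more regularity along $\Sigma$ than is stated in \eqref{normal}.

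Einstein edge-cone metrics were studied systematically by Atiyah and LeBrun [AL]. For K\"ahler metrics with a cone along a divisor there is a general existence theory, beginning with Donaldson [Do], Brendle [Br], and Jeffres, Mazzeo and Rubinstein [JMR]. In dimension three the curvature is constant, and the angle was deformed by Hodgson and Kerckhoff [HK]. With symmetry there are explicit families, such as those in [AL] and the hyperbolic black holes used for round entangling surfaces [HMSY]. Li and Sun [LS] have recently deformed the angle among toric Einstein four-manifolds. At the angles $2\pi/q$, $q\in\mathbb{N}$, the problem is a smooth one on an orbifold, and examples were obtained by gluing in [FP].

Without such assumptions, the closest results we know are linear or formal. Montcouquiol [Mo] constructed infinitesimal Einstein deformations that change the angles of hyperbolic cone-manifolds. Dong and Marolf [DM] constructed formal series solutions near $\Sigma$.

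Our use of two gauges parallels Wang's study [Wa] of the Dirichlet-to-Neumann map at conformal infinity, whose terminology we follow. There the linearized equation is solved in the Bianchi gauge, where it is elliptic. The solution is then compared with the geodesic normal form, in which the Dirichlet and Neumann data are the coefficients of two indicial roots and the Neumann data are trace-free. We do the same with $\Sigma$ in place of the conformal infinity. Here the trace condition \eqref{tracefree} is arranged by the change of gauge, which requires inverting $J_\Sigma$.

Two further devices let us avoid inverting any operator on a cone. The first is an explicit integral operator that moves the Neumann data from the root $1$ to the root $1/\beta$. The second is to use the Bianchi identity in place of a nonlinear gauge condition, as in Hamilton's implicit function theorem for exact sequences [Ha].

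Section \ref{s2} describes the geometry near $\Sigma$ and the linearized operators. Section \ref{s3} sets up weighted spaces in which $L_g$ and $J_\Sigma$ are invertible. In Section \ref{s4} we pass to the normal form. In Section \ref{s5} we change the angle and show that the Einstein operator depends analytically on it. Section \ref{s6} proves Theorem \ref{main}, and Section \ref{s7} gives the area law and the examples.

\section{Geometric Setting and Linearization}\label{s2}

From now on $\Sigma$ is minimal. Put
$$p=\frac{n+1}{1-\alpha},\qquad \eta=\frac1{2p},\qquad \epsilon=\frac1\beta-1.$$
Locally $W^{1,p}\subset C^{0,\alpha}$ and $r^{-2\eta}\in L^p$. The word \textit{analytic} refers to real-analytic maps between Banach spaces.

\begin{lemma}\label{geometry}
$M$ and $\Sigma$ have bounded geometry, and all derivatives of the second fundamental form $\II$ are bounded. For some $r_0\in(0,1)$ the normal exponential map identifies the normal disc bundle of radius $2r_0$ with a tube $\mathcal{T}=\{r<2r_0\}$, with uniform bounds. In case {\rm(PE)}, the sectional curvatures of $g$ tend to $-1$ and $|\II|\to0$ at infinity.
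\end{lemma}

\begin{proof}
Only (PE) needs an argument, and the limit of the curvature is standard. For $\bar g=x^2g$ we have $\II_g=\II_{\bar g}+x^{-1}\bar g\otimes(\bar\nabla x)^\perp$. Taking the trace shows that $x^{-1}(\bar\nabla x)^\perp$ is bounded. Hence $|\II_g|_g=O(x)$.

Dilate by $1/x(q)$ about points $q\in\Sigma$ tending to infinity. Since $\overline\Sigma$ is embedded and $C^2$, the pair $(M,\Sigma)$ converges to hyperbolic space with a single totally geodesic subspace. This bounds the injectivity radii and the width of the tube from below. Higher derivatives are bounded by interior estimates for the Einstein equation in harmonic coordinates and for the minimal surface system.
\end{proof}

An orthonormal frame of the normal bundle over a coordinate ball $U\subset\Sigma$ gives a \textit{Fermi chart} $\{|z|<2r_0\}\times U$, with coordinates $z=(r\cos\theta,r\sin\theta)$ and $y$. We cover $\mathcal{T}$ by such charts with uniform bounds, and all constants below are independent of the chart. Indices $a,b,c$ are normal, $i,j$ are tangential, and Greek indices are both.

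Let $\Theta=\partial_\theta$, and let $\vartheta=d\theta+A$, $A=A_i(y)dy^i$, be the connection form of the normal bundle. These are globally defined up to a common sign. Let $\gamma_0$ be the induced metric of $\Sigma$, pulled back to $\mathcal{T}$. Fix a cut-off $\chi(r)$ equal to $1$ for $r\leq r_0/2$ and supported in $r<r_0$, and put $\hat r=\min(r,1)$.

Write $\delta=-\dv$ and $\delta^*X=\frac12\Lie_Xg$, and let $B=\delta+\frac12d\tr$ be the Bianchi operator of $g$. We normalize $\mathring R$ by $\mathring Rg=Ric(g)$. The linearization of $Ric-\lambda\,\cdot$ at $g$ is
\begin{equation}\label{linear}
E'=\tfrac12L_g-\delta^*B;
\end{equation}
see [Be]. Diffeomorphism invariance gives $E'\delta^*=0$, and the Bianchi identity gives $BE'=0$. Hence
\begin{equation}\label{commute}
L_g\,\delta^*B=2\delta^*B\,\delta^*B=\delta^*B\,L_g.
\end{equation}

Let $\{e_i\}$ be an orthonormal frame of $\Sigma$ and $\xi$ a normal vector. The variation of the mean curvature vector under a variation $h$ of the metric is given by
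\begin{equation}\label{meancurv}
\langle H'(h),\xi\rangle=\sum_i\Big((\nabla_{e_i}h)(e_i,\xi)-\tfrac12(\nabla_\xi h)(e_i,e_i)\Big)-\sum_{i,j}h(e_i,e_j)\langle\II(e_i,e_j),\xi\rangle .
\end{equation}
Since $\Sigma$ is minimal, $H'(\Lie_Xg)=-J_\Sigma X^\perp$, where
$$J_\Sigma\xi=\nabla^*\nabla\xi-\sum_i\big(R(\xi,e_i)e_i\big)^\perp-\sum_{i,j}\langle\II(e_i,e_j),\xi\rangle\II(e_i,e_j).$$

\section{Weighted Spaces}\label{s3}

\subsection{The Weight}
In case (C) let $w=1$. In case (PE), the deformation cannot decay along $\Sigma$, so we use a weight that decays only away from it. Let $\rho$ be a smooth function on $\partial\overline{M}$ that equals $\operatorname{dist}_{g_0}(\cdot,\partial\Sigma)^2$ near $\partial\Sigma$ and is positive elsewhere. Let $w$ be a positive smooth function on $M$ such that, near $\partial\overline{M}$,
$$w=t^{3/4},\qquad t=\frac{x^2}{x^2+\rho}.$$
We write $\Delta=\dv\operatorname{grad}$ on functions.

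\begin{lemma}\label{weight}
The functions $w$ and $|d\log w|$ are bounded, and $w$ is bounded below on $\mathcal{T}$. In case {\rm(PE)}, $-\Delta w\geq(\frac94-Cx)w$.
\end{lemma}

\begin{proof}
The first assertions follow from $|d\rho|^2\leq C\rho$ and the transversality of $\overline\Sigma$. Next,
$$\Delta w=\big((x\partial_x)^2-nx\partial_x+x^2\Delta_{g_0}\big)w+O(x)w.$$
Near $\partial\Sigma$ we have $|d\rho|^2=4\rho$ and $\Delta_{g_0}\rho=4+O(\sqrt\rho)$. With $m=\frac32$ this gives
\begin{gather*}
\frac{x\partial_xw}{w}=m(1-t),\qquad \frac{(x\partial_x)^2w}{w}=m^2(1-t)^2-2mt(1-t),\\
\frac{x^2\Delta_{g_0}w}{w}=-2mt+m(m+2)t(1-t)+O(x).
\end{gather*}
These formulas also hold away from $\partial\Sigma$, where $t=O(x^2)$. Therefore
$$-\Delta w/w=m(n-m)(1-t)+2mt+O(x)\geq\tfrac94-Cx. \qedhere$$
\end{proof}

\subsection{Parametrix and Invertibility}
Let $Y$ have bounded geometry, and let $w>0$ be smooth with $|d\log w|$ bounded. For $s\in\mathbb{R}$ put
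$$\|u\|_{W^{s,p}_w}=\sup_{q\in Y}\,w(q)^{-1}\|u\|_{W^{s,p}(B(q))},$$
where $B(q)$ is the ball about $q$ of a fixed small radius. For non-integer $s$ we use Sobolev-Slobodeckij spaces. Write $L^p_w=W^{0,p}_w$ and $C^\infty_w=\bigcap_sW^{s,p}_w$. The next proof uses the barrier method of Graham and Lee [GL].

\begin{proposition}\label{iso}
Let $P=\nabla^*\nabla+Z$ act on a metric bundle of bounded geometry over $Y$, where $Z$ is symmetric with all derivatives bounded. Let $\zeta$ be the lowest eigenvalue of $Z$. Suppose that $-\Delta w+\zeta w\geq cw$ outside a compact set, for some $c>0$, and that $P$ has no $L^2$ kernel. Then $P:W^{s+2,p}_w\to W^{s,p}_w$ is an isomorphism for every $s$.
\end{proposition}

\begin{proof}
Choose $\psi\in C^\infty_c(Y)$ so that $-\Delta w+(\zeta+\psi)w\geq cw$ everywhere, and put $P_1=P+\psi$. For compactly supported $u$, Kato's inequality gives
$$\int\langle P_1u,u\rangle\geq\int\Big(-\frac{\Delta w}{w}+\zeta+\psi\Big)|u|^2\geq c\int|u|^2.$$
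So the Dirichlet problem for $P_1$ is uniquely solvable on smooth compact domains. Where $u\neq0$ we have $-\Delta|u|+(\zeta+\psi)|u|\leq|P_1u|$. Evaluating at a maximum of $|u|/w$, we find that the Dirichlet solutions satisfy
$$\sup|u|/w\leq c^{-1}\sup|P_1u|/w.$$
The same estimate holds on $Y$ for every $u\in C^\infty_w$. To see this, replace $w$ by $we^{\tau d}$, where $d\geq0$ is proper with bounded gradient and Laplacian, and let $\tau\downarrow0$. By exhaustion, $P_1$ is bijective on $C^\infty_w$, and $P_1^{-1}f\in L^2$ if $f$ has compact support.

Patch local parametrices with a uniform partition of unity, as in [Sh]. This gives a bounded parametrix $W^{s,p}_w\to W^{s+2,p}_w$ whose left and right errors take values in $C^\infty_w$. Hence $P_1$ is an isomorphism for every $s$, and its compact perturbation $P$ is Fredholm of index zero. If $Pu=0$, then $u=P_1^{-1}(\psi u)\in L^2$, so $u=0$.
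\end{proof}

\begin{corollary}\label{inverses}
Under the hypotheses of Theorem \ref{main}, for every $s$ the maps
$$L_g:W^{s+2,p}_w(M)\to W^{s,p}_w(M),\qquad J_\Sigma:W^{s+2,p}_1(\Sigma)\to W^{s,p}_1(\Sigma)$$
are isomorphisms.
\end{corollary}

\begin{proof}
In case (C) the condition at infinity is empty. In case (PE), $\zeta\to-2$ at infinity for $L_g$, and Lemma \ref{weight} applies. For $J_\Sigma$ we have $\zeta\to n-1$, and we use the weight $1$.
\end{proof}

\subsection{Traces and Hardy Inequalities}
We use the following trace theorem [Tr]. For $k=2,3$, the map
\begin{equation}\label{trace}
W^{k,p}(\mathbb{R}^2\times\mathbb{R}^{n-1})\to\prod_{|\kappa|<k}W^{k-|\kappa|-2/p,\,p}(\mathbb{R}^{n-1}),\qquad u\mapsto(\partial_z^\kappa u|_{z=0}),
\end{equation}
is bounded and has a bounded linear right inverse. By a uniform partition of unity, the same holds on $\mathcal{T}$ in our spaces, with extensions supported in $r<r_0$.

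Suppose $F\in W^{1,p}$ vanishes on $\Sigma$. Then $F(z)=r\int_0^1(\partial_rF)(tz)\,dt$ in a Fermi chart. Dilating by $t\leq 1$ increases $L^p$ norms by at most $t^{-2/p}$, and $p>2$. Hence
\begin{equation}\label{hardy}
\|F/r\|_{L^p}\leq C\|\partial_rF\|_{L^p},\qquad\|F/r^2\|_{L^p}\leq C\|r^{-1}\partial_rF\|_{L^p}.
\end{equation}
The dual exponent $p'$ is less than $2$. So the usual Hardy inequality in the normal planes gives
\begin{equation}\label{dualhardy}
\|X/\hat r\|_{L^{p'}}\leq C\|X\|_{W^{1,p'}}\qquad\text{for all }X\in W^{1,p'}_0(B(q)).
\end{equation}
Cutting off near $\Sigma$ then shows that $C^\infty_c(B(q)\setminus\Sigma)$ is dense in $W^{1,p'}_0(B(q))$.

\section{Gauge Fixing}\label{s4}

Let $\mathscr{X}$ be the closed subspace of symmetric 2-tensors $h\in W^{2,p}_w$ such that, for every vector $\xi$ normal to $\Sigma$,
\begin{equation}\label{gauge}
h(\xi,\cdot)=0,\qquad(\nabla_\xi h)(\xi,\cdot)=0,\qquad\xi(\tr h)=0.
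\end{equation}
The first two conditions preserve the geodesic normal form to first order along $\Sigma$. The third is the linearization of \eqref{tracefree}.

\subsection{Choice of Gauge}
\begin{proposition}\label{choice}
There is a bounded linear map $\mathcal{G}:W^{2,p}_w\to\mathscr{X}$ of the form $\mathcal{G}h=h+\Lie_Xg$, with $X\in W^{3,p}_w$. In particular $E'\mathcal{G}=E'$.
\end{proposition}

\begin{proof}
We make three successive corrections, and call the corrected tensor $h$ each time. Each vector field is obtained from its normal jets by the right inverse of \eqref{trace}. Jets that are not specified are taken to be zero.

First, $H'(h)\in W^{1-2/p,p}_1(\Sigma)$ by \eqref{meancurv}. Take $X|_\Sigma=J_\Sigma^{-1}H'(h)$, which lies in $W^{3-2/p,p}_1(\Sigma)$ by Corollary \ref{inverses}. After this correction $H'(h)=0$. The other two vector fields vanish on $\Sigma$, so they preserve this condition.

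Second, take $X|_\Sigma=0$ and
$$\nabla_aX_b=-\tfrac12h_{ab},\qquad\nabla_aX_i=-h_{ai}\qquad\text{on }\Sigma.$$
These data lie in $W^{2-2/p,p}_1$. After this correction $h(\xi,\cdot)=0$.

Third, let $X$ vanish on $\Sigma$ together with its first derivatives. Write $X_{\mu,ab}$ for its second normal derivatives. Along $\Sigma$,
$$\nabla_c(\Lie_Xg)_{ab}=X_{a,bc}+X_{b,ac},\qquad\nabla_c(\Lie_Xg)_{ai}=X_{i,ac}.$$
Choose the following data, which lie in $W^{1-2/p,p}_1$:
$$X_{c,ab}=-\tfrac12(\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab}),\qquad X_{i,ab}=-\tfrac12(\nabla_ah_{bi}+\nabla_bh_{ai}).$$
After this correction $\nabla_ch_{ab}=0$ and $(\nabla_\xi h)(\xi,\cdot)=0$.

Since $h(\xi,\cdot)=0$ along $\Sigma$, the first and last terms of \eqref{meancurv} cancel. Since also $\nabla_ch_{ab}=0$, we obtain $\xi(\tr h)=-2\langle H'(h),\xi\rangle=0$.
\end{proof}

\subsection{Normal Form}
For small $h\in\mathscr{X}$, regard $h$ as an endomorphism and put $g^h=g(e^h\cdot,\cdot)$. On $\mathcal{T}$ let $\gamma^h=\gamma^h_{ij}dy^idy^j$ be the horizontal part of $g^h$, and let $u$ be its logarithm:
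$$\gamma^h_{ij}=g^h(\partial_i-A_i\Theta,\ \partial_j-A_j\Theta),\qquad u=\log(\gamma_0^{-1}\gamma^h).$$
On each normal disc, $u$ is a function with values in the symmetric endomorphisms of a fixed tangent space of $\Sigma$. Since $W^{2,p}_w$ is a Banach algebra, $g^h-g$ and $u$ are analytic functions of $h$ with values in $W^{2,p}_w$. The exponential is used because it makes the minimality of $\Sigma$ a linear condition on $h$.

\begin{lemma}\label{fermi}
In each Fermi chart there is a $C^{0,\alpha}$ one-form $b$ on $U$ such that
\begin{equation}\label{fermiform}
g^h-\gamma^h=dr^2+r^2(d\theta+b)^2+O(r^{1+\alpha}).
\end{equation}
Moreover $\partial_a\tr u=0$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal{R}=z^a\partial_a$. The first two conditions in \eqref{gauge} say that $h(\mathcal{R},\cdot)=o(r^2)$. By the Gauss lemma,
$$g^h(\mathcal{R},\cdot)=g(\mathcal{R},\cdot)+o(r^2)=z^adz^a+o(r^2).$$
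Thus on $\Sigma$ we have $g^h_{ab}=\delta_{ab}$, $g^h_{ai}=0$ and $\partial_ag^h_{b\mu}+\partial_bg^h_{a\mu}=0$. It follows that $\partial_cg^h_{ab}=0$, and that $\partial_ag^h_{bi}$ is skew in $a,b$. Also $g^h_{ij}-\gamma^h_{ij}=O(r^2)$. Since $g^h\in C^{1,\alpha}$, this proves \eqref{fermiform}.

Consequently $\det\gamma^h=(1+o(r))\det g^h=(1+o(r))\,e^{\tr h}\det g$. On $\Sigma$, the normal derivatives of $\det g$ vanish by minimality, and those of $\tr h$ vanish by \eqref{gauge}.
\end{proof}

\section{Einstein Equation near the Edge}\label{s5}

\subsection{Change of Indicial Root}
In a Fermi chart, the Laplacian of the two-dimensional cone of angle $2\pi\beta$ is
$$\Delta^\perp_\beta=r^{-2}\big((r\partial_r)^2+\beta^{-2}\partial_\theta^2\big).$$
Call $\phi$ a \textit{first mode} if $\partial_\theta^2\phi=-\phi$. The projection onto first modes,
$$u^{(1)}(r,\theta,y)=\frac1\pi\int_0^{2\pi}u(r,\theta+\sigma,y)\cos\sigma\,d\sigma,$$
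is bounded on $W^{2,p}$. On $\Sigma$, $u^{(1)}$ vanishes and has the same normal derivatives as $u$.

For a first mode $\phi\in W^{2,p}$ supported in $r\leq r_0$, define
$$V_\epsilon\phi(z,y)=\int_0^1t^\epsilon\phi(z/t,y)\,dt,\qquad T_\epsilon\phi=\phi-\epsilon V_\epsilon\phi.$$
These are again first modes supported in $r\leq r_0$, and the definitions do not depend on the chart. Let $D$ denote the Euclidean derivative in $(z,y)$.

\begin{lemma}\label{twist}
For $|\epsilon|<\eta$, each of the expressions
$$r^{\eta-1}V_\epsilon\phi,\quad r^\eta DV_\epsilon\phi\ \in L^\infty,\qquad D\partial_iV_\epsilon\phi,\quad rD^2V_\epsilon\phi,\quad\Delta^\perp_\beta T_\epsilon\phi\ \in L^p$$
is a bounded linear operator of $\phi\in W^{2,p}$, depending analytically on $\epsilon$ in the operator norm.
\end{lemma}

\begin{proof}
The integrand vanishes unless $t\geq r/r_0$. We have $|\phi|\leq Cr\|\phi\|$ and $|D\phi|\leq C\|\phi\|$, where $\|\phi\|$ is the $W^{2,p}$ norm. Hence
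$$r^{-1}|V_\epsilon\phi|+|DV_\epsilon\phi|\leq C\|\phi\|\int_{r/r_0}^1t^{-1-\eta}dt\leq Cr^{-\eta}\|\phi\|.$$
Both $|D\partial_iV_\epsilon\phi|$ and $r|D^2V_\epsilon\phi|$ are bounded by $C\int_0^1t^{-1-\eta}|D^2\phi|(z/t,y)\,dt$. For the second we use $r\leq r_0t$. By Minkowski's inequality, the $L^p$ norm of this integral is at most
$$\|D^2\phi\|_{L^p}\int_0^1t^{-1-\eta+2/p}dt<\infty.$$
The power series of $t^\epsilon$ in $\epsilon$ is dominated by $t^{-\eta}$, so these four operators are analytic in $\epsilon$.

Integration by parts in $t$ gives $(r\partial_r-\beta^{-1})V_\epsilon\phi=-\phi$. Therefore
$$(r\partial_r-\beta^{-1})T_\epsilon\phi=(r\partial_r-1)\phi.$$
On first modes, $r^2\Delta^\perp_\beta=(r\partial_r+\beta^{-1})(r\partial_r-\beta^{-1})$. So
$$\Delta^\perp_\beta T_\epsilon\phi=\Delta^\perp_1\phi+\epsilon\,r^{-2}(r\partial_r-1)\phi.$$
The function $F=(r\partial_r-1)\phi$ vanishes on $\Sigma$, and $r^{-1}\partial_rF=\partial_r^2\phi\in L^p$. Now apply \eqref{hardy}.
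\end{proof}

\subsection{Connection of the Cone}
The flat metric $dr^2+\beta^2r^2d\theta^2+|dy|^2$ has the orthonormal coframe $dr,\ \beta r\,d\theta,\ dy^i$. We identify tensors for different $\beta$ by their components in these coframes. The connection coefficients in these frames do not depend on $\beta$, and the unit angular derivative is $(1+\epsilon)r^{-1}\partial_\theta$. So the Levi-Civita connection of the cone becomes
$$D^\beta=D+\epsilon\,d\theta\otimes\Lie_\Theta.$$

\begin{lemma}\label{invariant}
Let $k\in W^{2,p}$ be a tensor in a Fermi chart such that $k|_\Sigma$ and $Dk|_\Sigma$ are invariant under rotations of the normal planes. Then $D^\beta k\in L^\infty$ and $(D^\beta)^2k\in L^p$. Both are polynomials in $\epsilon$ whose coefficients have norm at most $C\|k\|_{W^{2,p}}$.
\end{lemma}

\begin{proof}
Write $\Lie_\Theta=D_\Theta+\mathcal{J}$, where $\mathcal{J}$ is the algebraic action of the infinitesimal rotation, and put $F=\Lie_\Theta k$. Since $\mathcal{J}k=0$ on $\Sigma$, we have $|F|\leq Cr\|k\|_{W^{2,p}}$. This proves the claim for $D^\beta k$.

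Next, $DF=\Lie_\Theta Dk=D_\Theta Dk+\mathcal{J}Dk$, and $\mathcal{J}Dk\in W^{1,p}$ vanishes on $\Sigma$. The first inequality in \eqref{hardy} gives $DF/r\in L^p$, and the second then gives $F/r^2\in L^p$. Finally,
$$(D^\beta)^2k=D^2k+\epsilon\big(D(d\theta\otimes F)+d\theta\otimes DF\big)+\epsilon^2\,d\theta\otimes d\theta\otimes\Lie_\Theta F.$$
The coefficients of $\epsilon$ and $\epsilon^2$ are bounded by $C(|DF|/r+|F|/r^2)$.
\end{proof}

\subsection{Einstein Operator}
Let $h\in\mathscr{X}$ be small, and let $u$ be as in Section \ref{s4}, with trace-free part $\operatorname{tf}u$. On $\mathcal{T}\setminus\Sigma$ put
$$\phi=\chi\,(\operatorname{tf}u)^{(1)},\qquad v=(u-\phi)+T_\epsilon\phi,\qquad\Gamma=\gamma_0e^v,\qquad I_\beta=\mathrm{Id}+(\beta-1)\chi\,\Theta\otimes\vartheta.$$
Thus $I_\beta$ is a bundle map that stretches the angular direction. Define
\begin{equation}\label{ansatz}
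g_{\beta,h}=I_\beta^*(g^h-\gamma^h)+\Gamma\quad\text{on }\mathcal{T}\setminus\Sigma,\qquad g_{\beta,h}=g^h\quad\text{for }r\geq r_0.
\end{equation}
The two definitions agree on their overlap, and $g_{1,h}=g^h$. By Lemma \ref{twist}, $g_{\beta,h}-g$ is analytic in $(\beta,h)$ with values in $wL^\infty$, and
\begin{equation}\label{close}
|g_{\beta,h}-g|+\hat r\,|\nabla(g_{\beta,h}-g)|\leq C\big(|\beta-1|+\|h\|_{W^{2,p}_w}\big)w.
\end{equation}

\begin{proposition}\label{analytic}
The map $\mathcal{E}(\beta,h)=Ric(g_{\beta,h})-\lambda g_{\beta,h}$, computed on $M\setminus\Sigma$, is analytic from a neighborhood of $(1,0)$ in $\mathbb{R}\times\mathscr{X}$ to $L^p_w$. It satisfies $\mathcal{E}(1,0)=0$ and $\partial_h\mathcal{E}(1,0)=E'$.
\end{proposition}

\begin{proof}
On $r\geq r_0/4$, the tensor $g_{\beta,h}-g$ is analytic with values in $W^{2,p}_w$, and the claim is clear. So we work in a Fermi chart with $r<r_0/2$. In this proof, a statement $F\in L^q$ means that $(\beta,h)\mapsto F$ is analytic with values in $L^q$, uniformly in the chart.

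In the chart, $I_\beta=N_\beta I^0_\beta$, where
$$N_\beta=\mathrm{Id}+(\beta-1)\Theta\otimes A,\qquad I^0_\beta=\mathrm{Id}+(\beta-1)\Theta\otimes d\theta.$$
Pull-back by $I^0_\beta$ is the identification of coframes made above. Under it, $g_{\beta,h}$ becomes
$$G=k+\Gamma,\qquad k=N_\beta^*(g^h-\gamma^h).$$
Since $N_\beta$ is smooth, $k$ lies in $W^{2,p}$. By Lemma \ref{fermi},
$$k=dr^2+r^2\big(d\theta+b+(\beta-1)A\big)^2+O(r^{1+\alpha}).$$
So Lemma \ref{invariant} applies to $k$. Also $r^{-1}(k-|dz|^2)\in L^\infty$, and inverting $G$ gives
\begin{equation}\label{blocks}
r^{-1}(G^{ab}-\delta^{ab}),\quad r^{-1}G^{ai},\quad r^{-1}(G^{ij}-\Gamma^{ij})\ \in L^\infty.
\end{equation}

By Lemma \ref{fermi}, the normal derivatives of $u-\phi$ and of $\tr v=\tr u$ vanish on $\Sigma$. So Lemma \ref{invariant} applies to these scalar quantities as well. Together with Lemma \ref{twist}, this gives
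$$v,\ r^\eta D^\beta v\in L^\infty,\qquad D^\beta\partial_iv,\quad r(D^\beta)^2v,\quad\Delta^\perp_\beta v,\quad(D^\beta)^2\tr v\ \in L^p.$$
A product of two first derivatives is $O(r^{-2\eta})$ and hence lies in $L^p$. Put $S_{abij}=D^\beta_aD^\beta_b\Gamma_{ij}$. The chain rule shows that all other components of $(D^\beta)^2\Gamma$ lie in $L^p$, and that
\begin{equation}\label{S}
rS_{abij},\qquad\delta^{ab}S_{abij},\qquad\Gamma^{ij}S_{abij}\ \in L^p.
\end{equation}
For the last of these we use $\log\det\Gamma=\log\det\gamma_0(y)+\tr v$, which gives
$$\Gamma^{ij}S_{abij}=D^\beta_aD^\beta_b\tr v+\tr\big(\Gamma^{-1}D^\beta_a\Gamma\,\Gamma^{-1}D^\beta_b\Gamma\big).$$

Since $D^\beta$ is flat,
$$2Ric(G)_{\mu\nu}=G^{\sigma\tau}\big(D^\beta_\sigma D^\beta_\mu G_{\nu\tau}+D^\beta_\sigma D^\beta_\nu G_{\mu\tau}-D^\beta_\sigma D^\beta_\tau G_{\mu\nu}-D^\beta_\mu D^\beta_\nu G_{\sigma\tau}\big)+\mathcal{Q}_{\mu\nu},$$
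where $\mathcal{Q}$ is quadratic in $D^\beta G$ with coefficients polynomial in $G^{-1}$. Every term lies in $L^p$ except possibly those containing $S$. In the four second-order terms, $S$ appears as
$$G^{aj}S_{abij},\qquad G^{aj}S_{abij},\qquad G^{ab}S_{abij},\qquad G^{ij}S_{abij}.$$
These lie in $L^p$ by \eqref{blocks} and \eqref{S}. This proves analyticity. The last assertions hold because $g_{1,h}=g+h+O(h^2)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

\begin{proof}
On $L^p_w$ define
$$\Pi=2\delta^*BL_g^{-1}=2L_g^{-1}\delta^*B.$$
The two expressions agree by \eqref{commute}. By Corollary \ref{inverses} with $s=-2$,
\begin{equation}\label{Pi}
\|\Pi f\|_{L^p_w}\leq C\|Bf\|_{W^{-1,p}_w}.
\end{equation}
By \eqref{linear}, $2E'L_g^{-1}=\mathrm{Id}-\Pi$. Since $BE'=0$, it follows that $\Pi(\mathrm{Id}-\Pi)=0$.

Let $\mathcal{S}=2\mathcal{G}L_g^{-1}:L^p_w\to\mathscr{X}$, with $\mathcal{G}$ as in Proposition \ref{choice}. Then $E'\mathcal{S}=\mathrm{Id}-\Pi$. Consider the equation
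\begin{equation}\label{ift}
\mathcal{E}(\beta,\mathcal{S}f)+\Pi f=0,\qquad f\in L^p_w.
\end{equation}
By Proposition \ref{analytic}, its left side is analytic and vanishes at $(1,0)$, and its derivative in $f$ there is the identity. So \eqref{ift} has an analytic solution $f(\beta)$ for $\beta$ near $1$, with $f(1)=0$. Put
$$h=\mathcal{S}f(\beta),\qquad g_\beta=g_{\beta,h},\qquad E=Ric(g_\beta)-\lambda g_\beta.$$
Then $\|h\|_{W^{2,p}_w}\leq C|\beta-1|$, so \eqref{close} gives \eqref{decay}. Also $E=-\Pi f$, and hence $\Pi E=E$.

We claim that $E=0$. The contracted Bianchi identity holds weakly for $W^{2,p}_{loc}$ metrics, by smooth approximation. So for every vector field $X\in C^\infty_c(B(q)\setminus\Sigma)$,
$$\int\big\langle E-\tfrac12(\tr_{g_\beta}E)g_\beta,\ \Lie_Xg_\beta\big\rangle_{g_\beta}\,dvol_{g_\beta}=0.$$
Keep $E$ fixed and replace $g_\beta$ by $g$ everywhere else. The integral then becomes the distributional pairing $2\langle BE,X\rangle$. By \eqref{close} and \eqref{dualhardy},
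$$|\langle BE,X\rangle|\leq C|\beta-1|\int|E|\big(|\nabla X|+|X|/\hat r\big)\leq C|\beta-1|\,w(q)\,\|E\|_{L^p_w}\|X\|_{W^{1,p'}}.$$
Such $X$ are dense in $W^{1,p'}_0(B(q))$, so $\|BE\|_{W^{-1,p}_w}\leq C|\beta-1|\,\|E\|_{L^p_w}$. Now \eqref{Pi} gives
$$\|E\|_{L^p_w}=\|\Pi E\|_{L^p_w}\leq C|\beta-1|\,\|E\|_{L^p_w}.$$
Therefore $E=0$ for $\beta$ near $1$.

It remains to check \eqref{normal} and \eqref{tracefree}. Near $\Sigma$ we have $I_\beta^*\vartheta=\beta\vartheta$, so \eqref{fermiform} gives
$$I_\beta^*(g^h-\gamma^h)=dr^2+\beta^2r^2\big(\vartheta+\beta^{-1}(b-A)\big)^2+O(r^{1+\alpha}).$$
Write $\phi=r\varphi$, with $\varphi=\varphi_0(\theta,y)+O(r^\alpha)$. Then
$$V_\epsilon\phi=r\int_r^{r_0}(r/s)^\epsilon\varphi(s)\,\frac{ds}{s}.$$
For $|\epsilon|<\alpha$ it follows that
$$T_\epsilon\phi=r^{1/\beta}\kappa+O(r^{1+\alpha}),\qquad\kappa=r_0^{-\epsilon}\varphi_0-\epsilon\int_0^{r_0}s^{-1-\epsilon}\big(\varphi(s)-\varphi_0\big)\,ds.$$
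Here $\kappa(\theta,y)$ is a continuous trace-free first mode. Also $u-\phi=u|_\Sigma+O(r^{1+\alpha})$. Since $2/\beta\geq1+\alpha$ for $\beta$ near $1$, exponentiating gives
$$\Gamma=\gamma+r^{1/\beta}(K_1\cos\theta+K_2\sin\theta)+O(r^{1+\alpha}),\qquad\gamma=\gamma^h|_\Sigma.$$
The $\gamma$-trace of the middle coefficient is $\tr\kappa=0$.
\end{proof}

\section{Area Law and Examples}\label{s7}

The derivation in [LM] and [Dg] rests on the statement that the derivative of the action with respect to the angle is the area of $\Sigma$. For an Einstein metric the action is a multiple of the volume. So in the closed case the statement is the following formula of Schl\"afli type; compare [RS]. We do not treat the renormalization needed in case (PE).

\begin{proposition}
In case {\rm(C)}, the metrics of Theorem \ref{main} satisfy
$$\lambda\,\frac{d}{d\beta}\operatorname{Vol}(M,g_\beta)=2\pi\operatorname{Vol}(\Sigma,\gamma),$$
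where $\gamma$ is the Dirichlet data of $g_\beta$.
\end{proposition}

\begin{proof}
Let $\dot g=\partial_\beta g_\beta$ and $\omega=\dv\dot g-d\tr\dot g$, with all operations taken in $g_\beta$. The scalar curvature does not depend on $\beta$, so $\dv\omega=\lambda\tr\dot g$ on $M\setminus\Sigma$.

Use the notation of Proposition \ref{analytic}, and put $e=\beta r\,d\theta$. The bounds on $k$ and $\Gamma$ are analytic in $\beta$, so they also hold for the $\beta$-derivatives. Since $\partial_\beta e=\beta^{-1}e$, we have
$$\dot g=2\beta^{-1}e\otimes e+\dot g',\qquad|\dot g'|\leq C,\qquad|D^\beta\dot g'|\leq Cr^{-\eta}.$$
The connection of $g_\beta$ differs from $D^\beta$ by $O(r^{-\eta})$. On the flat cone, $\dv(e\otimes e)=-dr/r$. With \eqref{blocks}, this gives $\omega=-2(\beta r)^{-1}dr+O(r^{-\eta})$.

Integrate over $\{r\geq s\}$, whose boundary has area $2\pi\beta s\,(\operatorname{Vol}(\Sigma,\gamma)+o(1))$. Letting $s\to0$ gives $\lambda\int\tr\dot g=4\pi\operatorname{Vol}(\Sigma,\gamma)$. The derivative of the volume is $\frac12\int\tr\dot g$.
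\end{proof}

Hyperbolic metrics are non-degenerate. Indeed, Koiso's Bochner formula (see [Be]) gives $L_g\geq n-1$ on trace-free tensors, while $L_g=\nabla^*\nabla+2n$ on multiples of $g$. Also $J_\Sigma\geq\nabla^*\nabla+n-1-|\II|^2$. Hence we have the following.

\begin{corollary}
Theorem \ref{main} applies whenever $g$ is hyperbolic and $\Sigma$ is minimal with $|\II|^2<n-1$. In particular it applies to every closed embedded totally geodesic submanifold of codimension two in a closed hyperbolic manifold of dimension at least three.
\end{corollary}

For the holographic example, regard $\mathbb{R}^{n-1}\subset\mathbb{R}^n$ as lying at infinity of $\mathbb{H}^n\subset\mathbb{H}^{n+1}$ in the half-space model. Let $\Omega\subset\mathbb{R}^{n-1}$ be a smooth bounded domain that is strictly star-shaped, meaning that the position vector is transverse to $\partial\Omega$. Then $\partial\Omega$ bounds a complete minimal hypersurface $\Sigma_\Omega\subset\mathbb{H}^n$ which is a smooth radial graph ([HL], [GS]). For $n\geq3$ its closure is $C^2$ and meets the boundary orthogonally ([Li], [To]).

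\begin{corollary}
Theorem \ref{main} applies to $\Sigma_\Omega\subset\mathbb{H}^{n+1}$ for every such $\Omega$ and every $n\geq3$.
\end{corollary}

\begin{proof}
The normal bundle is spanned by two parallel unit fields, the normal to $\mathbb{H}^n$ and the normal $\xi$ to $\Sigma_\Omega$ in $\mathbb{H}^n$. The operator $J_\Sigma$ preserves this splitting. On the first factor it equals $-\Delta+n-1$, which is positive.

On the second factor, the dilation Killing field $Z$ gives a positive Jacobi field $\varphi=\langle Z,\xi\rangle$. It is comparable to $1/x$, so it is not in $L^2$. Suppose $\psi$ is an $L^2$ Jacobi field. For cut-off functions $\chi_j\to1$ with $|\nabla\chi_j|\to0$ uniformly,
$$\int\varphi^2\,|\nabla(\chi_j\psi/\varphi)|^2=\int\chi_j\psi\,J_\Sigma(\chi_j\psi)=\int|\nabla\chi_j|^2\psi^2\to0.$$
So $\psi$ is a constant multiple of $\varphi$, and therefore zero.
\end{proof}

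Finally, the proof allows two variations. First, the components of $\Sigma$ may be given different angles, since their tubes are disjoint. Second, in case (C), suppose a compact group of isometries preserves $\Sigma$. Then non-degeneracy is needed only for invariant sections. The extension operator in Proposition \ref{choice} can be averaged, and every other construction is equivariant. If the group is $\mathbb{Z}_q$, $q\geq2$, fixing $\Sigma$ and rotating its normal planes by $2\pi/q$, there are no invariant normal fields. So for non-degenerate $g$, the quotient carries Einstein metrics with every cone angle close to $2\pi/q$ along $\Sigma$.

\end{document}
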